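\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbf C}
\newcommand{\bF}{\mathbf F}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\HH}{\mathrm H}
\newcommand{\Het}{\mathrm H_{\textup{\'et}}}
\newcommand{\Hcris}{\mathrm H_{\mathrm{cris}}}
\newcommand{\Hdr}{\mathrm H_{\mathrm{dR}}}
\newcommand{\Htr}{\mathrm H_{\mathrm{tr}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
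\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Ordinary reductions of symplectic varieties]{Hasse--Witt invariants and ordinary reductions of irreducible symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X$ be a smooth proper variety of dimension $n$ over a perfect field of positive characteristic. The stable rank of Frobenius on $\HH^n(X,\cO_X)$ is called its \emph{Hasse--Witt invariant}. Following Bloch and Kato, $X$ is \emph{ordinary} if its sheaves of exact differential forms have no cohomology. When the canonical bundle is trivial, the Hasse--Witt invariant is $0$ or $1$, and it is $1$ if $X$ is ordinary. Ordinarity is a priori much stronger, since it constrains the cohomology in every degree.

A conjecture usually attributed to Serre predicts that a smooth projective variety over a number field has ordinary reduction at a set of places of positive density \cite[Conjecture 6.0.1]{JR}, and even of density $1$ after a finite extension. For varieties with trivial canonical bundle, the Beauville--Bogomolov decomposition \cite{Bea83} singles out three classes:
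\begin{itemize}
\item abelian varieties, for which the conjecture is known in dimension at most $2$ \cite[Chapter VI]{DMOS} and open in general;
\item Calabi--Yau varieties of dimension at least $3$, for which it is open in general;
\item irreducible symplectic varieties, which are the subject of this paper.
\end{itemize}

Let $X$ be a projective irreducible symplectic variety over a number field $K\subset\bC$, with second Betti number $b_2$ and geometric Picard number $\rho$. Druel \cite{Dru} proved that if $\rho\ge2$ or $b_2$ is even, then the reductions of $X$ have nonzero Hasse--Witt invariant at a set of places of positive density, and of density $1$ over some finite extension of $K$.

We prove the full ordinarity conjecture for every such $X$, with no condition on $\rho$ or $b_2$, and we determine both the density and the smallest extension. Let $\Htr\subset\HH^2(X(\bC),\bQ(1))$ be the transcendental part. By Zarhin \cite{Zar83}, the endomorphisms of this Hodge structure form a number field $E$. We view $E$ as a subfield of $\bC$ through its action on the line $\HH^{2,0}$. We fix an integral model of $X$ and write $X_v$ for its fibre at a finite place $v$.

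\begin{theo}\label{theo:main}
Let $X$ be a projective irreducible symplectic variety over a number field $K\subset\bC$. The extension $KE/K$ is Galois, and there is a finite set $\cV$ of places of $K$ with the following properties.
\begin{enumerate}
\item For $v\notin\cV$, the Hasse--Witt invariant of $X_v$ is nonzero if and only if $X_v$ is ordinary.
\item If $v\notin\cV$ and $X_v$ is ordinary, then $v$ splits completely in $KE$.
\item Outside a set of density $0$, every place that splits completely in $KE$ is a place of ordinary reduction.
\end{enumerate}
The places of ordinary reduction therefore have density exactly
\[
\frac1{[KE:K]}\ \ge\ \frac1{b_2-\rho}.
\]
Over a finite extension $K'\subset\bC$ of $K$, they have density $1$ if and only if $E\subset K'$.
\end{theo}

For K3 surfaces, density $1$ after a finite extension is due to Joshi and Rajan \cite{JR} and to Bogomolov and Zarhin \cite{BZ}, following Ogus. Joshi \cite{Jos} obtained positive density for motives of K3 type, a statement which concerns only $\HH^2$ in our setting. Sawin \cite{Saw} found the exact density for abelian surfaces. Building on his method and on \cite{CLMPT}, Can and Lin \cite{CL} obtained the density $1/[KE:K]$ for non-CM K3 surfaces with $E$ abelian over $\bQ$, under a condition on the monodromy group and a parity condition. They report that an unpublished manuscript of Sawin treats all K3 surfaces, so we claim Theorem \ref{theo:main} as new only in dimension at least $4$.

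In those dimensions, Zou \cite{Zou} showed that a good reduction is Frobenius split exactly when $\Hcris^2$ has a part of slope $0$. Ito and Zou \cite{IZ}, after Tang and Zou \cite{TZ}, proved the Mumford--Tate conjecture in all degrees. This ties the higher Galois representations to $\HH^2$ after a finite extension, and offers another approach to their Newton polygons. We do not use these results.

The proof has two independent parts. The first takes place in characteristic $p$. Druel observed that the Hasse--Witt invariant is governed by the image $C(\sigma)$ of the symplectic form under the Cartier operator. We show that the Lefschetz property of $C(\sigma)$, combined with Serre duality, carries the vanishing of the cohomology of exact forms from each degree to the next. This gives the following result. It requires no irreducibility, no lifting, no bound on $p$ and no assumption on torsion.

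\begin{theo}\label{theo:charp}
Let $(X,\sigma)$ be a smooth proper symplectic variety over a perfect field of characteristic $p>0$. The following are equivalent:
\begin{enumerate}
\item the Hasse--Witt invariant of $X$ is nonzero;
\item $X$ is Frobenius split;
\item $C(\sigma)$ is everywhere nondegenerate;
\item $X$ is ordinary.
\end{enumerate}
\end{theo}

Frobenius splitting was known to imply ordinarity for surfaces \cite{JR} and for varieties with trivial tangent bundle \cite{MS}. It does not do so in general \cite{JR}.

The second part is arithmetic. It uses neither the Tate conjecture nor semisimplicity, and it therefore applies to every variety with $h^{2,0}=1$.

\begin{theo}\label{theo:h20}
Let $Y$ be a smooth projective variety over a number field $K$ with $h^{2,0}(Y)=1$. There is a unique finite Galois extension $L/K$ such that:
\begin{enumerate}
\item for all but finitely many $v$, if Frobenius is nonzero on $\HH^2(Y_v,\cO_{Y_v})$, then $v$ splits completely in $L$;
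\item the converse holds outside a set of density $0$.
\end{enumerate}
Moreover $[L:K]\le b_2(Y)-\rho(Y)$. If $Y$ is a resolution of a projective variety $X$ with symplectic singularities, then the places $v$ for which $X_v$ is Frobenius split have density $1/[L:K]$.
\end{theo}

The last assertion covers all singular projective primitive symplectic varieties. We also determine the Newton polygon of $\HH^2(Y_v)$ for a set of places of density $1$ (Proposition \ref{prop:height}).

Finally, let $X$ be any smooth projective symplectic variety over a number field. After a finite extension of the ground field there is a finite \'etale cover
\begin{equation}\label{eq:cover}
A\times Z_1\times\dots\times Z_s\longrightarrow X,
\end{equation}
where $A$ is an abelian variety and the $Z_j$ are irreducible symplectic.

\begin{coro}\label{coro:reducible}
Suppose that \eqref{eq:cover} is defined over the number field $K\subset\bC$, and let $E_j$ be the endomorphism field of $Z_j$. Outside a set of places of density $0$, the variety $X_v$ is ordinary if and only if $A_v$ is ordinary and $v$ splits completely in $KE_1\cdots E_s$.

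In particular, every smooth projective symplectic variety over a number field whose geometric fundamental group is finite has ordinary reduction at a set of places of density $1$ after a finite extension.
\end{coro}

Since $A\times A$ is symplectic for every abelian variety $A$, the density $1$ statement for all symplectic varieties is equivalent to the same statement for all abelian varieties. We do not prove the latter.

\section{Notation and background}

\subsection{Symplectic varieties}
All varieties are geometrically integral.

\begin{defi}
A smooth variety $X$ is \emph{symplectic} if it carries a closed $2$-form $\sigma$ which is everywhere nondegenerate. A proper symplectic variety is \emph{irreducible} if $h^1(X,\cO_X)=0$ and $h^0(X,\Omega^2_X)=1$.
\end{defi}

This is the definition used in \cite{Dru}. For complex projective varieties it implies simple connectedness \cite[Theorem 1]{Sch}, so it agrees with the usual one. In characteristic $0$, a normal variety has \emph{symplectic singularities} if its smooth locus carries a symplectic form which extends to a regular form on a resolution. Such singularities are rational and Gorenstein \cite[Proposition 1.3]{Bea00}.

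\subsection{Galois representations}\label{ss:galois}
Let $K$ be a number field. For a finite place $v$, we write $p_v$ for the residue characteristic, $D_v\subset\Gal(\bar K/K)$ for a decomposition group and $F_v$ for a geometric Frobenius element. Densities are natural densities. The places with prime residue field have density $1$. If $L$ and $L'$ are finite Galois extensions of $K$ and, outside a set of density $0$, every place split completely in $L$ splits completely in $L'$, then $L'\subset L$.

We use the Chebotarev theorem in the following form \cite[Th\'eor\`eme 10]{Ser81}. Let $G$ be the Zariski closure of the image of an $\ell$-adic representation of $\Gal(\bar K/K)$ which is unramified almost everywhere. Let $Z\subset G$ be a Zariski closed subset, stable under conjugation, which contains no connected component of $G$. Then the places $v$ with $F_v\in Z$ have density $0$.

Let $Y$ be smooth and projective over $K$, and let $v\mid\ell$. By Faltings \cite{Fal88,Fal89}, the representation $\Het^2(Y_{\bar K},\bQ_\ell(1))$ of $D_v$ is Hodge--Tate, and the weights $-1,0,1$ have multiplicities $h^{2,0},h^{1,1},h^{2,0}$. At a place of good reduction it is crystalline, and the associated filtered isocrystal is the Tate twist of $\Hcris^2$ with the Hodge filtration.

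\subsection{Ordinary varieties}
Let $X$ be smooth and proper of dimension $n$ over a perfect field $k$ of characteristic $p>0$, with absolute Frobenius $F$. Let $B^i\subset Z^i\subset F_*\Omega^i_X$ be the $\cO_X$-modules of locally exact forms and of closed forms. There are exact sequences of locally free sheaves
\begin{gather}
0\to B^i\to Z^i\xrightarrow{\ C\ }\Omega^i_X\to0,\label{eq:C}\\
0\to Z^i\xrightarrow{\ \iota\ }F_*\Omega^i_X\xrightarrow{\ d\ }B^{i+1}\to0.\label{eq:iota}
\end{gather}
The Cartier operator $C$ is multiplicative, and it satisfies $C(f^p)=f$ and $C(f^{p-1}df)=df$. We call a sheaf \emph{acyclic} if all its cohomology groups, including $\HH^0$, vanish. The variety $X$ is \emph{ordinary} if every $B^i$ is acyclic. If the crystalline cohomology is torsion free, this means that the Newton and Hodge polygons coincide in every degree \cite[\S7]{BK}.

\section{Some preliminaries}

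\subsection{Divided powers}
Let $M$ be a locally free sheaf of finite rank on a scheme, and let $\alpha$ be a section of $\bigwedge^2M$. The divided power $\alpha^{[r]}\in\bigwedge^{2r}M$ has as coefficients, in a local basis, the Pfaffians of the principal $2r\times2r$ submatrices of $\alpha$. If $\alpha=\sum_j\alpha_j$ and each $\alpha_j$ is \emph{decomposable}, that is, a product of two sections of $M$, then
\begin{equation}\label{eq:dp}
\alpha^{[r]}=\sum_{j_1<\dots<j_r}\alpha_{j_1}\wedge\dots\wedge\alpha_{j_r}.
\end{equation}
This formula and the independence of the basis are polynomial identities over $\bZ$. They hold because $\alpha^{[r]}=\alpha^r/r!$ in characteristic $0$. If $M$ has rank $2m$, then $\alpha$ is nondegenerate exactly when $\alpha^{[m]}$ vanishes nowhere.

The usual Lefschetz isomorphism fails in small characteristic. The next lemma replaces it. The operator $w$ in the proof is the classical expression of the Weyl element of $\mathrm{SL}_2$ in divided powers.

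\begin{lemm}\label{lemm:lefschetz}
Suppose that $M$ has rank $2m$ and that $\alpha$ is nondegenerate. For $0\le i\le m$, the map
\[
{\textstyle\bigwedge^iM}\longrightarrow\bigoplus_{r\ge m-i}{\textstyle\bigwedge^{i+2r}M},\qquad x\longmapsto(\alpha^{[r]}\wedge x)_r,
\]
has a globally defined linear retraction.
\end{lemm}

\begin{proof}
Locally $M$ has a basis $e_1,f_1,\dots,e_m,f_m$ such that $\alpha=\sum_j u_j$ with $u_j=e_j\wedge f_j$. The bivector $\pi=\sum_j e_j^*\wedge f_j^*$ does not depend on this basis. Let $\mathsf L_r$ be multiplication by $\alpha^{[r]}$. Let $\Lambda_a$ be contraction with $\pi^{[a]}$, with the convention that $e_j^*\wedge f_j^*$ sends $u_j$ to $1$. The globally defined operator
\[
w=\sum_{a\ge0}(-1)^a\Lambda_a\mathsf L_{a+m-i}:\ {\textstyle\bigwedge^iM\longrightarrow\bigwedge^{2m-i}M}
\]
factors through the map of the lemma. It suffices to show that $w$ is an isomorphism, which is a local question.

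The exterior algebra has a basis of monomials $y\wedge u_S$ of the following form. One chooses $J\subset\{1,\dots,m\}$, with complement $N$. The factor $y$ is a product of one of $e_j,f_j$ for each $j\in J$, and $u_S=\prod_{j\in S}u_j$ with $S\subset N$. By \eqref{eq:dp}, $\mathsf L_r$ sums over all ways of adding $r$ elements of $N$ to $S$, and $\Lambda_a$ sums over all ways of removing $a$ elements.

Suppose that $y\wedge u_S$ has degree $i$. Then $m-i=|N|-2|S|$, so $w(y\wedge u_S)$ is a combination of monomials $y\wedge u_{S''}$ with $|S''|=|N|-|S|$. The coefficient of such a monomial is
\[
\sum_{S\cup S''\subset S'\subset N}(-1)^{|S'|-|S''|}.
\]
It vanishes unless $S\cup S''=N$, that is, unless $S''=N\setminus S$. Hence $w(y\wedge u_S)=(-1)^{|S|}\,y\wedge u_{N\setminus S}$, and $w$ sends a basis to a basis.
\end{proof}

\subsection{The Cartier operator}
Let $X$ be a smooth variety of dimension $n$ over a perfect field $k$ of characteristic $p>0$.

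\begin{lemm}\label{lemm:cartier}
If $\alpha$ is a closed $2$-form on $X$, then $\alpha^{[r]}$ is closed and $C(\alpha^{[r]})=C(\alpha)^{[r]}$.
\end{lemm}

\begin{proof}
In local \'etale coordinates, write $C(\alpha)=\sum_{i<j}f_{ij}\,dx_i\wedge dx_j$. By \eqref{eq:C}, we have locally
\[
\alpha=\sum_{i<j}f_{ij}^p\,x_i^{p-1}x_j^{p-1}\,dx_i\wedge dx_j+\sum_i dg_i\wedge dx_i
\]
for suitable functions $g_i$. Each term is closed and decomposable, and its image under $C$ is decomposable (possibly zero). Apply \eqref{eq:dp} to $\alpha$ and to $C(\alpha)$, and use the multiplicativity of $C$.
\end{proof}

The following duality is well known; see \cite[\S1]{Mil}.

\begin{lemm}\label{lemm:duality}
If $X$ is proper, then $B^i$ is acyclic if and only if $B^{n+1-i}$ is acyclic.
\end{lemm}

\begin{proof}
The map $C:F_*\omega_X\to\omega_X$ is the trace of the finite flat morphism $F$. Hence the pairings
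\[
F_*\Omega^j_X\otimes F_*\Omega^{n-j}_X\longrightarrow\omega_X,\qquad \alpha\otimes\beta\longmapsto C(\alpha\wedge\beta),
\]
are perfect. Since $C$ kills exact forms, the transpose of $d:F_*\Omega^{i-1}_X\to F_*\Omega^i_X$ is, up to sign, $d:F_*\Omega^{n-i}_X\to F_*\Omega^{n+1-i}_X$. These maps have locally free cokernels, so their images satisfy $B^{n+1-i}\simeq\mathcal Hom(B^i,\omega_X)$. Serre duality gives the result.
\end{proof}

\subsection{Frobenius splitting}
A variety $X$ over $k$ is \emph{Frobenius split} if $\cO_X\to F_*\cO_X$ has an $\cO_X$-linear retraction. We recall a standard criterion.

\begin{lemm}\label{lemm:split}
Let $X$ be a normal proper variety of dimension $n$ over $k$ with $\omega_X\simeq\cO_X$. Then $X$ is Frobenius split if and only if Frobenius is nonzero on the line $\HH^n(X,\cO_X)$. If $X$ is smooth, this holds if and only if $C$ is nonzero on $\HH^0(X,\omega_X)$.
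\end{lemm}

\begin{proof}
By duality, Frobenius on $\HH^n(X,\cO_X)$ is the transpose of the restriction map
\[
\Hom(F_*\cO_X,\omega_X)\longrightarrow\Hom(\cO_X,\omega_X)\simeq k.
\]
Since $\omega_X\simeq\cO_X$, this map is nonzero exactly when a retraction exists. For smooth $X$ it is the Cartier operator on global $n$-forms.
\end{proof}

\section{Over a perfect field}

\begin{proof}[Proof of Theorem \ref{theo:charp}]
Write $\dim X=2m$. The form $\sigma^{[m]}$ trivializes $\omega_X$, and $C(\sigma^{[m]})=C(\sigma)^{[m]}$ by Lemma \ref{lemm:cartier}. A global section of $\omega_X$ is nonzero if and only if it vanishes nowhere. So Lemma \ref{lemm:split} shows that (1), (2) and (3) are equivalent. This is Druel's argument, with divided powers in place of powers. If $X$ is ordinary, then $B^1=F_*\cO_X/\cO_X$ is acyclic, and (1) follows.

Assume (3). We prove by induction on $i$, for $0\le i\le m$, that
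\begin{equation}\label{eq:induction}
B^j\text{ is acyclic for all }j\le i\text{ and all }j\ge2m+1-i.
\end{equation}
For $i=0$ these sheaves are zero. For $i=m$ the statement says that $X$ is ordinary.

Suppose that \eqref{eq:induction} holds for some $i<m$, and fix $q\ge0$. The sequences \eqref{eq:C} and \eqref{eq:iota} show that:
\begin{itemize}
\item[(a)] $C:\HH^q(X,Z^i)\to\HH^q(X,\Omega^i_X)$ is bijective;
\item[(b)] $\iota:\HH^q(X,Z^j)\to\HH^q(X,F_*\Omega^j_X)$ is bijective for every $j\ge2m-i$.
\end{itemize}
We claim that $\iota$ is injective on $\HH^q(X,Z^i)$. Let $z$ be in its kernel, and let $r\ge m-i$. Multiplication by the closed form $\sigma^{[r]}$ is a map of sheaves $Z^i\to Z^{i+2r}$, and
\[
\iota(\sigma^{[r]}\wedge z)=\sigma^{[r]}\wedge\iota(z)=0.
\]
Since $i+2r\ge2m-i$, it follows from (b) that $\sigma^{[r]}\wedge z=0$ in $\HH^q(X,Z^{i+2r})$. Applying $C$ and Lemma \ref{lemm:cartier}, we obtain
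\[
C(\sigma)^{[r]}\wedge C(z)=0\quad\text{in }\HH^q(X,\Omega_X^{i+2r}),\qquad\text{for every }r\ge m-i.
\]
The form $C(\sigma)$ is nondegenerate, and a split injection of sheaves is injective on cohomology. So Lemma \ref{lemm:lefschetz} gives $C(z)=0$, and $z=0$ by (a). This proves the claim.

By (a), and because $k$ is perfect, the spaces $\HH^q(X,Z^i)$ and $\HH^q(X,F_*\Omega^i_X)$ have the same finite dimension. Hence $\iota$ is bijective between them, for every $q$. By \eqref{eq:iota}, $B^{i+1}$ is acyclic. By Lemma \ref{lemm:duality}, so is $B^{2m-i}$. This is \eqref{eq:induction} for $i+1$.
\end{proof}

\section{Over a finite field}\label{sec:finite}

In this section $Y$ is a smooth projective variety over $\bF_q$, of characteristic $p$, with second Betti number $b$. We assume that its crystalline cohomology is torsion free and that its Hodge numbers in degree $2$ are $1,b-2,1$.

Let $P$ be the characteristic polynomial of geometric Frobenius on $\Het^2(Y_{\bar\bF_q},\bQ_\ell(1))$, for $\ell\ne p$. By Deligne \cite{Del}, $P$ is independent of $\ell$, its coefficients lie in $\bZ[1/p]$, and its complex roots have absolute value $1$. In particular the multiset of roots is stable under inversion. Fix a $p$-adic valuation $\ord$ on $\bar\bQ$ with $\ord(q)=1$.

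\begin{lemm}\label{lemm:slopes}
Either all roots of $P$ have valuation $0$, in which case we put $h=\infty$, or there is an integer $h\ge1$ such that $h$ roots have valuation $-1/h$, another $h$ have valuation $1/h$, and the others have valuation $0$. We have $h=1$ if and only if Frobenius is nonzero on $\HH^2(Y,\cO_Y)$.
\end{lemm}

\begin{proof}
By \cite{KM}, the valuations of the roots are the slopes of $\Hcris^2$ minus $1$. The Newton polygon lies above the Hodge polygon \cite[\S8]{BO}, so the negative valuations have sum at least $-1$. Each slope of an isocrystal, multiplied by its multiplicity, is an integer. Together with the symmetry of the roots, this gives the first assertion.

The multiplicity of the slope $0$ is the stable rank of Frobenius on $\Hcris^2/p=\Hdr^2(Y)$. This endomorphism is a composite
\[
\Hdr^2(Y)\to\HH^2(Y,\cO_Y)\to\Hdr^2(Y),
\]
where the second map is induced by $f\mapsto f^p$. The composite in the other order is Frobenius on $\HH^2(Y,\cO_Y)$. The two composites have the same stable rank.
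\end{proof}

We call $h$ the \emph{height} of $Y$. Let $t_r$ be the sum of the $r$-th powers of the roots of $P$.

\begin{lemm}\label{lemm:traces}
Suppose that $q=p>b$. For $1\le r<h$, the number $t_r$ is an integer in $[-b,b]$. If $h$ is finite, then $t_h$ is not an integer.
\end{lemm}

\begin{proof}
Let $a_r$ be the $r$-th elementary symmetric function of the roots. For $r<h$, both $t_r$ and $a_r$ lie in $\bZ[1/p]$ and have valuation greater than $-1$, so they are integers. Clearly $|t_r|\le b$. If $h$ is finite, then $\ord(a_h)=-1$, and Newton's identities give $t_h\equiv\pm h\,a_h$ modulo $\bZ$. As $h\le b<p$, we get $\ord(t_h)=-1$.
\end{proof}

For ordinary K3 surfaces, the next lemma goes back to Zarhin \cite{Zar93}.

\begin{lemm}\label{lemm:roots}
Suppose that $h=1$, and let $R$ be the set of roots of $P$ which are not roots of unity. The elements of $R$ are simple roots of $P$ and are conjugate over $\bQ$. If $\prod_{\alpha\in R}\alpha^{n_\alpha}$ is a root of unity, with $n_\alpha\in\bZ$, then $n_\alpha=n_{1/\alpha}$ for all $\alpha$. In particular, the quotient of two distinct elements of $R$ is not a root of unity.
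\end{lemm}

\begin{proof}
Consider a monic irreducible factor of $P$ over $\bQ$ with no root of negative valuation. It has integer coefficients, so it is cyclotomic by Kronecker's theorem. Since $P$ has exactly one root of negative valuation, counted with multiplicity, it has exactly one noncyclotomic irreducible factor, and this factor occurs once.

For each $\alpha\in R$, some conjugate of $\ord$ therefore takes the value $-1$ at $\alpha$, the value $1$ at $1/\alpha$, and the value $0$ at the other roots. Applying it to the given product yields $n_\alpha=n_{1/\alpha}$.
\end{proof}

\section{The method of Ogus and Sawin}\label{sec:method}

Let $Y$ be a smooth projective variety over a number field $K$ with $h^{2,0}(Y)=1$, and put $b=b_2(Y)$. Choose a finite set $\cV$ of places such that, for $v\notin\cV$, we have $p_v>b$ and $Y_v$ satisfies the assumptions of Section \ref{sec:finite}. For this it is enough to discard the small primes, the ramified primes, the places of bad reduction, and the places where the Hodge or de Rham cohomology of the model has torsion. Let $h_v$ be the height of $Y_v$.

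Fix a prime $\ell$ and an embedding $\bar\bQ\subset\bar\bQ_\ell$. Let $V$ be the semisimplification of $\Het^2(Y_{\bar K},\bar\bQ_\ell(1))$. It is self-dual, by hard Lefschetz and Poincar\'e duality. Let $G\subset\GL(V)$ be the Zariski closure of the image of $\Gal(\bar K/K)$. Its identity component $G^\circ$ is reductive. It is nontrivial, because $V$ has nonzero Hodge--Tate weights. Fix a maximal torus and a Borel subgroup $T\subset B\subset G^\circ$.

\subsection{Traces on the components}
For a connected component $\cC$ of $G$, let $h(\cC)$ be the least $r\ge1$ such that $x\mapsto\Tr(x^r)$ is not constant on $\cC$. Put $h(\cC)=\infty$ if there is no such $r$. The following argument is Sawin's \cite{Saw} for $r=1$. Higher coefficients of the characteristic polynomial are used in the same way in \cite{CLMPT,CL}.

\begin{lemm}\label{lemm:sawin}
For $v$ outside a set of density $0$, we have $h_v=h(F_vG^\circ)$.
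\end{lemm}

\begin{proof}
We consider only places $v\notin\cV$, prime to $\ell$, with prime residue field. Suppose that $\Tr(x^r)$ is constant on $\cC$. By Chebotarev, the constant lies in $\bZ[1/p]$ for infinitely many primes $p$, so it is an integer. Lemma \ref{lemm:traces} then shows that $h_v\ne r$ whenever $F_v\in\cC$. Hence $h_v\ge h(\cC)$ for such $v$.

If $h(\cC)=r$ is finite, $F_v\in\cC$ and $h_v>r$, then $F_v$ lies in
\[
\{x\in\cC:\ \Tr(x^r)\in\bZ\cap[-b,b]\}.
\]
This is a proper closed subset of $\cC$. The union of these subsets over the components is stable under conjugation, and we apply \S\ref{ss:galois}.
\end{proof}

Let $N$ be a common multiple of $b!$ and of the orders of all roots of unity of degree at most $b$ over $\bQ$. We call a place $v\notin\cV$, prime to $\ell$, \emph{generic} if:
\begin{itemize}
\item $h_v=h(F_vG^\circ)$;
\item the multiplicity of the eigenvalue $1$ of $x^N$, for $x\in F_vG^\circ$, takes its minimal value at $x=F_v$.
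\end{itemize}
The second condition excludes a proper closed subset of each component. So generic places have density $1$, and every component contains a Frobenius element of a generic place.

\subsection{The weights}
Let $\Phi=-\Phi$ be the set of nonzero weights of $T$ on $V$. As in the theory of Frobenius tori of Serre and Pink \cite{Pin}, we read its structure from a single Frobenius element.

\begin{lemm}\label{lemm:weights}
Let $v$ be a generic place with $F_v\in G^\circ$, and let $t\in T$ be $G^\circ$-conjugate to the semisimple part of $F_v$. Then $h_v=1$, and $\mu\mapsto\mu(t)$ is a bijection from $\Phi$ onto the set $R$ of Lemma \ref{lemm:roots} for $Y_v$. Every $\mu\in\Phi$ has multiplicity $1$. In any integral relation $\sum_{\mu\in\Phi}n_\mu\mu=0$, we have $n_\mu=n_{-\mu}$ for all $\mu$.
\end{lemm}

\begin{proof}
The trace is not constant on the nontrivial torus $T$, so $h_v=h(G^\circ)=1$. On $G^\circ$, the minimal multiplicity of the eigenvalue $1$ of $x^N$ is $\dim V^T$. Hence $\mu(t)^N\ne1$ for all $\mu\in\Phi$. Since $\mu(t)$ has degree at most $b$ over $\bQ$, it is not a root of unity. The nonzero weights, counted with multiplicity, therefore give exactly the eigenvalues of $F_v$ which are not roots of unity. The remaining assertions follow from Lemma \ref{lemm:roots}.
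\end{proof}

There is thus a canonical decomposition
\[
V=V^{G^\circ}\oplus\bigoplus_{i\in I}V_i,
\]
where the $V_i$ are nontrivial irreducible $G^\circ$-modules whose sets of nonzero weights partition $\Phi$. The Galois group permutes the $V_i$. Let $\Gamma$ be its image in the permutation group of $I$, and let $L/K$ be the corresponding Galois extension, so that $\Gal(L/K)=\Gamma$.

Each component $\cC$ contains an element $g$ normalizing $B$ and $T$, unique modulo $T$. This element permutes $\Phi$. We call an orbit $O\subset\Phi$ of $g$ \emph{symmetric} if $O=-O$, and \emph{asymmetric} otherwise. An asymmetric orbit is disjoint from its negative.

\begin{lemm}\label{lemm:orbits}
The number $h(\cC)$ is the least length of an asymmetric orbit of $g$, and it is $\infty$ if there is none. If $h(\cC)=1$, then every asymmetric orbit has length $1$.
\end{lemm}

\begin{proof}
Let $x\in\cC$. Its unipotent part lies in $G^\circ$, so its semisimple part lies in $\cC$. The semisimple part normalizes a Borel subgroup of $G^\circ$ and a maximal torus in it \cite[Theorem 7.5]{Ste}, and is therefore $G^\circ$-conjugate to an element of $Tg$. So $\cC$ and $Tg$ give the same characteristic polynomials.

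Let $t\in T$. On $V^T$, the element $tg$ acts as $g$ does. For an orbit $O$, let $V_O$ be the sum of the corresponding weight lines, and put $s_O=\sum_{\mu\in O}\mu$. The element $tg$ permutes these lines cyclically, and $(tg)^{|O|}$ acts on $V_O$ as the scalar $c_O\,s_O(t)$, where $c_O\ne0$ does not depend on $t$. Hence
\[
\Tr\bigl((tg)^r\bigr)=\Tr(g^r\mid V^T)+\sum_{O:\ |O|\text{ divides }r}|O|\,\bigl(c_O\,s_O(t)\bigr)^{r/|O|}.
\]
If $O$ is symmetric, then $s_O=0$. By Lemma \ref{lemm:weights}, the characters $(r/|O|)\,s_O$ attached to the asymmetric orbits in the sum are nontrivial and pairwise distinct. So this function of $t$ is nonconstant exactly when the length of some asymmetric orbit divides $r$. This proves the first assertion.

Suppose that $h(\cC)=1$. Choose a generic $v$ with $F_v\in\cC$, so that $h_v=1$. Choose $t\in T$ such that $tg$ and $F_v$ have the same characteristic polynomial. On $V^T$, and on $V_O$ for $O$ symmetric, the eigenvalues of $(tg)^N$ do not depend on $t$. For $O$ asymmetric, $(tg)^N$ acts on $V_O$ as a scalar which is a nonconstant function of $t$. Since $v$ is generic, none of these scalars equals $1$.

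An asymmetric orbit of length greater than $1$ would thus give a multiple eigenvalue of $F_v^N$ different from $1$. This contradicts Lemma \ref{lemm:roots} and the choice of $N$.
\end{proof}

\subsection{The abelian case}
Summands of dimension $1$ require a separate argument.

\begin{lemm}\label{lemm:hecke}
Suppose that some $V_i$ has dimension $1$. Then $G^\circ=T$, so that $I$ is identified with $\Phi$. Moreover, $\Gal(\bar\bQ/\bQ)$ acts transitively on $\Phi$, and this action commutes with $\Gamma$ and with $\mu\mapsto-\mu$.
\end{lemm}

\begin{proof}
Let $K'/K$ be the Galois extension with group $G/G^\circ$. The weight $\mu$ of $V_i$ extends to a character of $G^\circ$, and so gives a character $\chi$ of $\Gal(\bar K/K')$ of infinite order. This character is Hodge--Tate at the places above $\ell$. Hence it comes from an algebraic Hecke character \cite[Chapter III and its appendix]{Ser68}. Let $\tau\in\Gal(\bar\bQ/\bQ)$. Conjugating the Hecke character by $\tau$, we obtain a continuous character $\chi^\tau$ of infinite order such that $\chi^\tau(F_w)=\tau(\chi(F_w))$ for all places $w$ of $K'$ away from $\cV$ and $\ell$.

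The characteristic polynomial of $F_w$ on $V$ has rational coefficients, so $\chi^\tau(F_w)$ is one of its roots. Let $H\subset G^\circ\times\mathbf G_m$ be the Zariski closure of the image of $\Gal(\bar K/K')$ acting on $V\oplus\chi^\tau$. By Chebotarev, $\det(x-z)=0$ for all $(x,z)\in H$. The group $H^\circ$ is reductive, and it maps onto $G^\circ$ with central kernel.

Restrict this identity to a maximal torus of $H^\circ$ above $T$. As the torus is irreducible, the character $z$ coincides on it with a weight $\mu^\tau$ of $V$. Since $z$ is a character of $H^\circ$, the weight $\mu^\tau$ is orthogonal to all coroots. It therefore extends to a character of $G^\circ$, and $z=\mu^\tau(x)$ on $H^\circ$. So $\chi^\tau$ agrees with $\mu^\tau$ on an open subgroup. It follows that $\mu^\tau\in\Phi$, and that
\begin{equation}\label{eq:conj}
\mu^\tau(F_w)/\tau(\mu(F_w))\ \text{is a root of unity for all $w$ away from $\cV$ and $\ell$.}
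\end{equation}

Take $v$ and $t$ as in Lemma \ref{lemm:weights}; then $v$ splits completely in $K'$. By \eqref{eq:conj} and Lemma \ref{lemm:roots}, we have $\mu^\tau(t)=\tau(\mu(t))$. The elements of $R$ are conjugate, so every element of $\Phi$ has the form $\mu^\tau$. All weights of the faithful representation $V$ are thus orthogonal to all coroots, and $G^\circ=T$.

The construction now applies to every $\mu\in\Phi$, and \eqref{eq:conj} characterizes $\mu^\tau$. The formula $\mu^\tau(t)=\tau(\mu(t))$ shows that we have defined a transitive action, which commutes with $\mu\mapsto-\mu$. Finally, $(\gamma\mu)(F_{\gamma w})=\mu(F_w)$ for $\gamma\in\Gal(\bar K/K)$. So \eqref{eq:conj} gives $\gamma(\mu^\tau)=(\gamma\mu)^\tau$.
\end{proof}

\subsection{The height at a generic place}

\begin{prop}\label{prop:height}
The group $\Gamma$ acts freely on $I$. Let $v$ be a generic place, and let $f_v$ be its residue degree in $L/K$. If $G^\circ$ is a torus and some power of $F_v$ acts as $-1$ on $\Phi$, then $h_v=\infty$. In all other cases $h_v=f_v$. In particular, $h_v=1$ if and only if $v$ splits completely in $L$.
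\end{prop}

\begin{proof}
Let $\cC$ be a component of $G$, let $g\in\cC$ normalize $B$ and $T$, and let $f$ be the order of the image of $g$ in $\Gamma$. We show that all cycles of $g$ on $I$ have length $f$, which gives freeness, and we compute $h(\cC)$.

Suppose first that $G^\circ$ is a torus. By Lemma \ref{lemm:hecke}, the orbits of $g$ on $\Phi=I$ are permuted transitively by a group commuting with $g$. So they all have length $f$. If one orbit is symmetric, then $g^j\mu=-\mu$ for some $j$ and some $\mu$. By the same lemma, $g^j$ then acts as $-1$ on all of $\Phi$, and every orbit is symmetric. Lemma \ref{lemm:orbits} gives $h(\cC)=\infty$ in that case, and $h(\cC)=f$ otherwise.

Suppose now that $G^\circ$ is not a torus. By Lemma \ref{lemm:hecke}, every $V_i$ has dimension at least $2$. Its highest weight $\mu_i$ therefore pairs positively with the sum of the positive coroots. This sum is fixed by $g$, so the orbit of $\mu_i$ is asymmetric. We also have $g\mu_i=\mu_{gi}$.

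If $g$ fixes one element of $I$, then $h(\cC)=1$ by the first part of Lemma \ref{lemm:orbits}. By the second part, $g$ then fixes every $\mu_i$, and hence every element of $I$. This applies to all components, so $\Gamma$ acts freely and every cycle of $g$ on $I$ has length $f$. The length of any orbit on $\Phi$ is then a multiple of $f$, and the highest weights give asymmetric orbits of length exactly $f$. Hence $h(\cC)=f$.
\end{proof}

By the last assertion of the proposition and \S\ref{ss:galois}, the field $L$ does not depend on $\ell$.

\section{Over a number field}

We keep the notation of Section \ref{sec:method}. Since $L$ is independent of $\ell$, we may study a given place $v$ by taking $\ell=p_v$.

\begin{lemm}\label{lemm:local}
Let $v\notin\cV$ be any place with $h_v=1$, and put $p=p_v$. Then $\Het^2(Y_{\bar K},\bQ_p(1))$ contains a $D_v$-stable line of nonzero Hodge--Tate weight, and $v$ splits completely in $L$.
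\end{lemm}

\begin{proof}
The filtered isocrystal of this crystalline representation has slopes $-1,0,\dots,0,1$, and its filtration has the same jumps. The part of slope $-1$ is a line with Newton number $-1$. Its Hodge number is at least $-1$, and it is at most $-1$ by weak admissibility. This line is thus a weakly admissible subobject, and it corresponds to a subrepresentation \cite{CF}. Let $\eta:D_v\to\bQ_p^\times$ be the character of this subrepresentation. Its Hodge--Tate weight is nonzero.

Take $\ell=p$, and let $D'$ be the kernel of $D_v\to G/G^\circ$. Each nonzero Hodge--Tate weight has multiplicity $1$. So $\eta|_{D'}$ is nontrivial and occurs exactly once among the Jordan--H\"older factors of $\Het^2(Y_{\bar K},\bQ_p(1))$ as a $D'$-module. As $\eta$ takes values in $\bQ_p^\times$, the same is true in $V$. Hence $\eta|_{D'}$ occurs in exactly one $V_i$.

The character $\eta|_{D'}$ is invariant under conjugation by $D_v$, so $D_v$ fixes this index $i$. Since $\Gamma$ acts freely on $I$, the image of $D_v$ in $\Gamma$ is trivial.
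\end{proof}

\begin{lemm}\label{lemm:top}
Suppose that $Y$ is a resolution of a projective variety $X$ with symplectic singularities (we allow $Y=X$). For all but finitely many $v$, the variety $X_v$ is Frobenius split if and only if $h_v=1$.
\end{lemm}

\begin{proof}
Write $\dim X=2m$. The $m$-th power of the symplectic form is a nonzero form on $Y$. By Hodge symmetry, a generator $\xi$ of $\HH^2(Y,\cO_Y)$ satisfies $\xi^m\ne0$. The variety $X$ has rational singularities and $\omega_X\simeq\cO_X$. Hence $\HH^\bullet(X,\cO_X)=\HH^\bullet(Y,\cO_Y)$ as algebras, and $\xi^m$ generates $\HH^{2m}(X,\cO_X)$.

For all but finitely many $v$, the fibre $X_v$ is normal with trivial canonical sheaf, and these statements about cohomology remain true for $X_v$ and $Y_v$. If $F^*\xi=\lambda\xi$ there, then $F^*(\xi^m)=\lambda^m\xi^m$. We conclude by Lemmas \ref{lemm:split} and \ref{lemm:slopes}.
\end{proof}

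\begin{proof}[Proof of Theorem \ref{theo:h20}]
In view of Lemma \ref{lemm:slopes}, assertion (1) is Lemma \ref{lemm:local} and assertion (2) follows from Proposition \ref{prop:height}. Uniqueness follows from \S\ref{ss:galois}. Since $\Gamma$ acts freely, $[L:K]$ divides $|I|$. Divisor classes are fixed by an open subgroup of the Galois group, so $\dim V^{G^\circ}\ge\rho(Y)$ and $|I|\le b-\rho(Y)$. The last assertion follows from Lemma \ref{lemm:top} and the Chebotarev theorem.
\end{proof}

It remains to identify $L$ in the smooth symplectic case. We take $\bar K$ inside $\bC$.

\begin{prop}\label{prop:field}
If $Y=X$ is a projective irreducible symplectic variety over $K\subset\bC$, then $L=KE$.
\end{prop}

\begin{proof}
Suppose first that $b_2\ge4$. We use two results of Andr\'e \cite[\S\S1.5--1.6]{And}:
\begin{itemize}
\item[(i)] the Galois representation $\Het^2(X_{\bar K},\bQ_\ell(1))$ is semisimple, and $G^\circ$ is obtained by extension of scalars from the Mumford--Tate group of $\HH^2(X(\bC),\bQ(1))$;
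\item[(ii)] the motive $\HH^2(X)$ is abelian, so that its Hodge endomorphisms are absolute Hodge.
\end{itemize}
The commutant of the Mumford--Tate group on $\Htr$ is $E$. By (i), the $V_i$ are therefore the eigenspaces of $E$ on $\Htr\otimes\bar\bQ_\ell$.

By (ii), $E$ is the algebra of absolute Hodge endomorphisms of $\HH^2(X_{\bar K})$ which kill the divisor classes. Hence $\Gal(\bar K/K)$ acts on $E$, compatibly with the $\ell$-adic and de Rham realizations \cite[I, Proposition 2.9]{DMOS}. The $\ell$-adic realization shows that the kernel of this action is $\Gal(\bar K/L)$.

Let $\sigma$ be a symplectic form defined over $K$. For $e\in E$ write $e(\sigma)=\varepsilon(e)\sigma$ in $\Hdr^2(X)\otimes_K\bar K$, so that $\varepsilon$ is the chosen embedding of $E$. For $\gamma\in\Gal(\bar K/K)$ we have
\[
(\gamma e)(\sigma)=\gamma\bigl(e(\gamma^{-1}\sigma)\bigr)=\gamma(\varepsilon(e))\,\sigma.
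\]
Thus $\varepsilon$ is equivariant, and the kernel is also $\Gal(\bar K/KE)$.

Suppose now that $b_2=3$. Then $\Htr$ has dimension $2$. An ample class defined over $K$ gives a definite quadratic form on $\Htr$, which is Galois invariant on $\Htr\otimes\bQ_\ell$. The field $E$ is the imaginary quadratic field over which this form becomes isotropic. The nontrivial group $G^\circ$ is the special orthogonal group of the form, and $I$ is the set of the two isotropic lines.

Let $v\notin\cV$ have prime residue field $\bF_p$, with $p$ unramified in $KE$. Then $v$ splits completely in $KE$ if and only if $\Htr\otimes\bQ_p$ is isotropic. We take $\ell=p$.

If $h_v=1$, the line of Lemma \ref{lemm:local} lies in $\Htr\otimes\bQ_p$. It is isotropic, because its character has infinite order. So $v$ splits completely in $KE$. By Proposition \ref{prop:height} and \S\ref{ss:galois}, we get $KE\subset L$.

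Conversely, suppose that $v$ splits completely in $KE$. The two isotropic lines are then defined over $\bQ_p$. An open subgroup of $D_v$ acts on them by characters with the distinct Hodge--Tate weights $1$ and $-1$. So $D_v$ cannot exchange them, and $v$ splits completely in $L$. Hence $L\subset KE$.
\end{proof}

\section{Proof of Theorem \ref{theo:main}}

\begin{proof}[Proof of Theorem \ref{theo:main}]
We apply Sections \ref{sec:method} and 7 to $Y=X$. Enlarge $\cV$ so that, for $v\notin\cV$, the symplectic form reduces to a symplectic form on $X_v$ and the conclusion of Lemma \ref{lemm:top} holds. For such $v$, Theorem \ref{theo:charp} and Lemma \ref{lemm:top} give
\[
X_v\text{ is ordinary}\iff\text{the Hasse--Witt invariant of $X_v$ is nonzero}\iff h_v=1.
\]
This proves (1). By Proposition \ref{prop:field}, the field $KE$ equals $L$, so it is Galois over $K$ of degree at most $b_2-\rho$. Assertion (2) is Lemma \ref{lemm:local}, and (3) follows from Proposition \ref{prop:height}. The Chebotarev theorem gives the density. The last assertion follows by applying the density formula to $X_{K'}$.
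\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:reducible}]
We first justify \eqref{eq:cover}. Over $\bC$ it is the Beauville--Bogomolov decomposition \cite{Bea83}. No Calabi--Yau factor of dimension at least $3$ occurs: such a factor has no nonzero $1$-forms or $2$-forms, whereas the cover is symplectic. By spreading out and specializing, we obtain such a cover over $\bar\bQ$, and hence over a number field.

For all but finitely many $v$, the variety $X_v$ is symplectic and \eqref{eq:cover} reduces to a finite \'etale cover. Pullback along this cover identifies the lines of volume forms and commutes with $C$. By Lemma \ref{lemm:split}, $X_v$ and its cover have the same Hasse--Witt invariant. By the K\"unneth formula, this invariant is the product of those of the factors. The invariant of $A_v$ is nonzero if and only if $A_v$ is ordinary, because the top cohomology of $\cO_{A_v}$ is the determinant of $\HH^1(A_v,\cO_{A_v})$.

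By Theorem \ref{theo:charp}, $X_v$ is therefore ordinary if and only if $A_v$ and all the $Z_{j,v}$ are ordinary. The first assertion now follows from Theorem \ref{theo:main}. If the geometric fundamental group is finite, then $A=0$, and the second assertion follows by extending the ground field to $KE_1\cdots E_s$.
\end{proof}

\begin{rema}
The density over the ground field can be small, in every even dimension. The elliptic K3 surface $S$ over $\bQ$ given by $y^2=x^3+t(t^{11}-1)$ has a geometric automorphism which multiplies its $2$-form by a primitive $66$-th root of unity \cite{Kon}. As $[E:\bQ]\le21$, its endomorphism field is $\bQ(\zeta_{66})$, of degree $20$. The Hilbert scheme $S^{[m]}$ has the same transcendental Hodge structure. For every $m\ge1$, its primes of ordinary reduction therefore have density $1/20$.
\end{rema}

\end{document}
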